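# The weak type (1,1) Hörmander–Mikhlin theorem on group von Neumann algebras, with sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hörmander–Mikhlin multipliers attached to an $n$-dimensional cocycle are of weak type $(1,1)$ on the von Neumann algebra of every second countable unimodular group. The group need not be amenable and the symbol need not be radial. We also determine the regularity required. For $n\ge3$ the critical Sobolev index is $n-1$, and exactly $n-1$ derivatives are needed in Mikhlin's condition. The Euclidean index $n/2$, which has been stated to suffice for $L_p$-boundedness, does not.

## 1. The problem and the results

Let $G$ be a second countable unimodular locally compact group, for instance a countable discrete group. Let $\lambda$ be its left regular representation and $\mathcal LG$ its von Neumann algebra, with the Plancherel trace $\tau_G$. An *$n$-dimensional cocycle* consists of a continuous homomorphism $\alpha:G\to O(n)$ and a continuous map $b:G\to\mathbb R^n$ with $b(gh)=b(g)+\alpha_gb(h)$. A bounded Borel function $m$ on $\mathbb R^n$ defines the multiplier
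$$T_m\lambda(f)=\lambda\big((m\circ b)f\big)\qquad\text{on }L_2(\mathcal LG).$$
For a trace $\tau$, write $\tau\{|z|>t\}=\tau(1_{(t,\infty)}(|z|))$ and $\|z\|_{1,\infty}=\sup_{t>0}t\,\tau\{|z|>t\}$. The endpoint problem asks whether a Hörmander–Mikhlin condition on $m$ implies
$$\|T_mv\|_{1,\infty}\le C\|v\|_1 .$$

### Previous results

- Junge, Mei and Parcet [JMP1] introduced these multipliers and proved $L_p$ and $L_\infty\to\mathrm{BMO}$ estimates. In general they needed control of both a left and a right cocycle, or extra decay of the symbol. Theorem B1 of [JMP2] removes these restrictions for $1<p<\infty$; we return to it below.
- Cadilhac, Conde-Alonso and Parcet [CCP] singled out the missing $L_1$ endpoint. They proved it for *radial* symbols, for Herz–Schur multipliers and for Fourier multipliers on *amenable* groups.
- Parcet's ICM survey [P, Remark 1.3] poses two related problems, and both have recently been addressed. Tian [T] proved the weak type $(1,1)$ form of the Schur multiplier theorem of [CGPT] under its integer-order condition. Hong, Wang, Wang and Xu [HWWX] proved weak type $(1,1)$ for operator-valued convolution singular integrals under Hörmander's kernel condition, with applications by transference that include group algebras.

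### New results

Throughout, $n\ge2$ and $m$ is continuous away from $0$. Fix a radial $0\le\psi\in C_c^\infty(\{\frac12<|\xi|<2\})$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}\xi)=1$ for $\xi\neq0$. With $H^\sigma$ the $L_2$-Sobolev space, put
$$\|m\|_\sigma=|m(0)|+\sup_j\|\psi\,m(2^j\cdot)\|_{H^\sigma}.$$
The *Mikhlin condition of order $k$* requires $m\in C^k(\mathbb R^n\setminus\{0\})$ and $\sup_{\xi\ne0}|\xi|^{|\gamma|}|\partial^\gamma m(\xi)|<\infty$ for $|\gamma|\le k$.

The unit sphere $\mathbb S\subset\mathbb R^n$ and the group $O(n)$ carry their invariant probability measures. Let $\mathcal H_k$ be the space of spherical harmonics of degree $k$. These spaces are inequivalent irreducible representations of $O(n)$, of dimension $d_k\asymp(k+1)^{n-2}$. Let $\Pi_r$ be the orthogonal projection onto $\bigoplus_{2^r\le k+1<2^{r+1}}\mathcal H_k$. We measure angular regularity by
$$[m]_\beta=\sup_{\rho>0,\ r\ge0}2^{r\beta}\|\Pi_r\,m(\rho\,\cdot)\|_{L_2(\mathbb S)} .$$

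**Theorem 1.** *Let $\sigma>n/2$ and $\beta>n-\frac32$. For every $G$, every $n$-dimensional cocycle and every $v\in L_1(\mathcal LG)\cap L_2(\mathcal LG)$,*
$$\|T_mv\|_{1,\infty}\le C_{n,\sigma,\beta}\big(\|m\|_\sigma+[m]_\beta\big)\|v\|_1 .$$

**Corollary 2.** *$T_m$ is of weak type $(1,1)$, and bounded on $L_p(\mathcal LG)$ for $1<p<\infty$, in each of these cases:*

- *(a) $\|m\|_\sigma<\infty$ for some $\sigma>n-1$;*
- *(b) $m$ satisfies the Mikhlin condition of order $\max(2,n-1)$;*
- *(c) $m$ is radial and $\|m\|_\sigma<\infty$ for some $\sigma>n/2$.*

For $n=2$, (a) and (b) are the classical Euclidean conditions. For $n\ge3$, neither threshold can be lowered.

**Theorem 3.** *Let $n\ge3$. There are a countable discrete group $G$ and an $n$-dimensional cocycle such that each of the following classes contains a bounded $m\in C^\infty(\mathbb R^n)$ with $T_m$ unbounded on $L_p(\mathcal LG)$ for all $p>1$ close to $1$:*

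- *(i) the symbols with $\|m\|_\sigma<\infty$, for any given $\sigma<n-1$;*
- *(ii) the symbols satisfying the Mikhlin condition of order $n-2$.*

*By interpolation, these multipliers are not of weak type $(1,1)$.*

Theorem B1 of [JMP2] (I refer to the arXiv version; see also [P, Theorem 2.5]) asserts $L_p$-boundedness for all $1<p<\infty$ under a condition implied by $\|m\|_\sigma<\infty$ with $\sigma>n/2$. **Theorem 3 contradicts that statement for $n\ge3$**, and it contradicts the Mikhlin form, of order $\lfloor n/2\rfloor+1$, for $n\ge5$. Corollary 2 is a corrected version. Theorem 3 does not bear on the Riesz transform Theorems A1 and A2 of [JMP2]. Its proof, in Section 6, can be read on its own.

I have not compared the applications in [HWWX] with Corollary 2 in detail, and case (c) may overlap with them. Hörmander's kernel condition alone cannot settle the general problem, since the symbol in Theorem 3(i) satisfies it when $\sigma>n/2$.

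### Method

The starting point is the method of Potapov and Sukochev [PS, Lemmas 6–8 and Theorem 11]. To bound a double operator integral, they split off factors depending on one variable and write the rest as a Fourier average of elementary tensors, controlled by an $L_2$-Sobolev norm. This works in every semifinite algebra.

We apply it in the crossed product of the Euclidean motion group by $G$, where $T_m$ becomes a double operator integral. Følner sets are taken in the motion group, so $G$ need not be amenable.

The scales are summed by martingale methods [Cu, R, PR]. Tree filtrations for Schur multipliers also appear in [T, GPPW]. The new difficulty is that our symbol depends on a rotation variable at every scale, so it is not a bimodule martingale transform. Proposition 5 overcomes this.

## 2. Double operator integrals

In Sections 2–4, $(\mathcal M,\tau)$ is any semifinite von Neumann algebra, and $e$ is a spectral measure on $\Omega=\mathbb R^n\times O(n)$ with values in $\mathcal M$. No constant depends on $\mathcal M$ or $e$. We identify a bounded Borel function on $\Omega$ with its spectral integral.

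Left and right multiplication by $e$ commute on $L_2(\mathcal M)$, so they define a spectral measure on $\Omega\times\Omega$. A *symbol* is a bounded Borel function $\phi(R,x,y)$, regarded as a function of $((x,R),(y,R'))$ that does not depend on $R'$. Its spectral integral is the double operator integral $I_\phi$. The map $\phi\mapsto I_\phi$ is a $*$-homomorphism, and it turns bounded pointwise convergence into strong convergence. If $\phi=a(R,x)c(y)$, then $I_\phi v=avc$.

Define
$$\|\phi\|_{\mathfrak A}=\inf\Big\{\sup_{R,x}\|a(R,x)\|_{\ell_2}\,\sup_y\|c(y)\|_{\ell_2}:\ \phi=\sum_\ell a_\ell(R,x)c_\ell(y)\Big\},$$
with $a_\ell,c_\ell$ Borel. This norm dominates $\sup|\phi|$. Factor $v\in L_1\cap L_2$ as $v_1v_2$ with $\|v_1\|_2\|v_2\|_2=\|v\|_1$. Cauchy–Schwarz applied to $\sum_\ell\|a_\ell v_1\|_2\|v_2c_\ell\|_2$ gives the case $p=1$ of
$$\|I_\phi\|_{L_p\to L_p}\le\|\phi\|_{\mathfrak A}\qquad(1\le p<\infty).\tag{1}$$
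The other cases follow by interpolation with $L_2$ and duality.

Let $W(\phi)$ be the best constant in $\|I_\phi v\|_{1,\infty}\le W\|v\|_1$ for $v\in L_1\cap L_2$. We use the standard inequality
$$\tau\{|z+z'|>t+t'\}\le\tau\{|z|>t\}+\tau\{|z'|>t'\}\qquad(t,t'\ge0).\tag{2}$$
Together with Chebyshev's inequality in $L_2$, it gives
$$W(\phi)\le\sup_kW(\phi_k)\quad\text{if }\phi_k\to\phi\text{ boundedly and pointwise}.\tag{3}$$
Splitting the level $t$ in proportion to the numbers $W(\phi_i)^{1/2}$ gives, for uniformly convergent series,
$$W\Big(\sum_i\phi_i\Big)^{1/2}\le\sum_iW(\phi_i)^{1/2}.\tag{4}$$

The next lemma is our form of the Potapov–Sukochev Fourier argument.

**Lemma 4.** *Let $\sigma'>n/2$, $0<\varepsilon<\min(1,\sigma'-n/2)$, and let $h\in H^{\sigma'}$ be continuous. For a Borel map $u:\mathbb R^n\to\mathbb R^n$ put $h_u(R,x,y)=h\big(R^{-1}(u(y)-u(x))\big)$. Then*
$$\|h_u\|_{\mathfrak A}\le C\|h\|_{H^{\sigma'}},\qquad\|h_u-h_{u'}\|_{\mathfrak A}\le C\|u-u'\|_\infty^\varepsilon\,\|h\|_{H^{\sigma'}}.$$

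*Proof.* Write $\langle z\rangle=(1+|z|^2)^{1/2}$. For any real $a$, Fourier inversion gives
$$h\big(R^{-1}(y-x)\big)=c_n\int\Big[\langle z\rangle^{a}\,\hat h(R^{-1}z)\,e^{-iz\cdot x}\Big]\Big[\langle z\rangle^{-a}e^{iz\cdot y}\Big]dz .$$
For $a=\sigma'$, both brackets are uniformly bounded in $L_2(dz)\cong\ell_2$. This proves the first estimate.

For the second, replace $u(x)$ by $u'(x)$ using $a=\sigma'-\varepsilon$. Then replace $u(y)$ by $u'(y)$ using $a=\sigma'$. In both steps apply $|e^{iz\cdot x}-e^{iz\cdot x'}|\le2|z|^\varepsilon|x-x'|^\varepsilon$ and $\langle z\rangle^{\varepsilon-\sigma'}\in L_2$. ∎

## 3. Tree symbols

Let $\mathcal P_0,\dots,\mathcal P_J$ be countable Borel partitions of $\mathbb R^n$, each refining the next. Write $x\sim_jy$ if $x$ and $y$ lie in the same cell of $\mathcal P_j$. A *tree symbol* is a sum $\phi=\sum_{j=1}^J\phi_j$ in which each $\phi_j(R,x,y)$

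- vanishes unless $x\sim_jy$ and $x\not\sim_{j-1}y$;
- depends on $x$ and $y$ only through their cells in $\mathcal P_{j-1}$.

For each pair $(x,y)$, at most one $\phi_j(\cdot,x,y)$ is nonzero.

**Proposition 5.** *Let $V$ be an $N$-dimensional translation-invariant space of continuous functions on $O(n)$. Let $\phi$ be a tree symbol with $\phi(\cdot,x,y)\in V$ for all $x,y$, and suppose that*
$$\max_j\|\phi_j\|_{\mathfrak A}\le1,\qquad N^{1/2}\sup_{x,y}\|\phi(\cdot,x,y)\|_{L_2(O(n))}\le1.\tag{5}$$
*Then $W(\phi)\le C_\eta N^\eta$ for every $0<\eta<1$, where $C_\eta$ depends only on $\eta$.*

*Proof.* Let $(N^{1/2}a_\ell)_{\ell\le N}$ be an orthonormal basis of $V$. The function $\sum_\ell|a_\ell|^2$ does not depend on the basis, so it is translation invariant, hence constant. Thus
$$\phi=\sum_{\ell=1}^Na_\ell(R)\,\phi^\ell(x,y),\qquad\sum_\ell|a_\ell|^2=1,\qquad\sum_\ell|\phi^\ell|^2\le1,\tag{6}$$
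where each $\phi^\ell=\sum_j\phi^\ell_j$ is a tree symbol independent of $R$.

Put $e_Q=e(Q\times O(n))$ and $E_jv=\sum_{Q\in\mathcal P_j}e_Qve_Q$. These are the trace-preserving conditional expectations onto the increasing algebras $\mathcal M_j=\bigoplus_{Q\in\mathcal P_j}e_Q\mathcal Me_Q$. The symbol of $E_j$ is $1_{x\sim_jy}$. Hence, with $\Delta_j=E_j-E_{j-1}$, we have $I_{\phi_j}=\Delta_jI_{\phi_j}\Delta_j$, and likewise for $\phi_j^\ell$.

**Step 1: $\|I_\phi\|_{L_p\to L_p}\le C_p$ for $1<p<\infty$, independently of $N$.**

We use the noncommutative Burkholder inequality [JX]. For $2\le p<\infty$ and $f_j=\Delta_jf_j\in L_p$,
$$\Big\|\sum_jf_j\Big\|_p\asymp_p\Big(\sum_j\|f_j\|_p^p\Big)^{1/p}+\Big\|\sum_jE_{j-1}(f_j^*f_j)\Big\|_{p/2}^{1/2}+\Big\|\sum_jE_{j-1}(f_jf_j^*)\Big\|_{p/2}^{1/2}.\tag{7}$$
The semifinite case follows from the finite case by compressing with finite-trace projections of $\mathcal M_0$.

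Let $v\in L_p\cap L_2$, $u_j=\Delta_jv$ and $f_j=I_{\phi_j}u_j$, so that $I_\phi v=\sum_jf_j$. We compare the three terms of (7) for $(f_j)$ and $(u_j)$. Below, $Q$ and $Q'$ range over $\mathcal P_{j-1}$.

First, $\|f_j\|_p\le\|u_j\|_p$ by (1).

Second, $f_je_{Q'}=\varphi\,u_je_{Q'}$, where $\varphi=\phi_j(\cdot,\cdot,y)$ for any $y\in Q'$. Since $|\varphi|\le1$, we get $E_{j-1}(f_j^*f_j)\le E_{j-1}(u_j^*u_j)$.

Third,
$$e_Qf_je_{Q'}=\sum_\ell\phi_j^\ell(Q,Q')\,a_\ell\,e_Qu_je_{Q'}.$$
For scalars $c_\ell$ we have $(\sum c_\ell z_\ell)(\sum c_\ell z_\ell)^*\le(\sum|c_\ell|^2)\sum z_\ell z_\ell^*$. Using (6) and summing over $Q,Q'$ gives
$$E_{j-1}(f_jf_j^*)\le\Psi\big(E_{j-1}(u_ju_j^*)\big),\qquad\Psi(z)=\sum_\ell a_\ell za_\ell^* .$$
The map $\Psi$ does not depend on $j$. It is unital, completely positive and trace preserving, so it is a contraction on $L_{p/2}$.

Applying (7) twice, $\|I_\phi v\|_p\le C_p\|\sum_ju_j\|_p\le2C_p\|v\|_p$. The range $p<2$ follows by duality, because $\bar\phi$ satisfies the same hypotheses with $\bar V$.

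**Step 2: a Gundy decomposition.** This step follows [Cu, R, PR]. By (2) it suffices to treat $0\le v\in L_1\cap L_2$ with $\|v\|_1=1$. Fix $\mu>0$. Put $v_j=E_jv$ and $q_{-1}=1$, and for $0\le j\le J$ define
$$p_j=1_{(\mu,\infty)}(q_{j-1}v_jq_{j-1}),\quad q_j=q_{j-1}-p_j,\quad g_j=q_jv_jq_j,\quad w_j=p_jv_jp_j .$$
Then $p_j,q_j\in\mathcal M_j$, and
$$q_{j-1}v_jq_{j-1}=g_j+w_j,\qquad0\le g_j\le\mu,\qquad w_j\ge\mu p_j .$$
With $q=q_J$ it follows that
$$\mu\,\tau(1-q)\le\sum_j\|w_j\|_1=\sum_j\tau(p_jv)\le1.\tag{8}$$

For $j\ge1$, applying $E_{j-1}$ gives $g_{j-1}=E_{j-1}g_j+E_{j-1}w_j$. Define
$$g=\sum_{j=1}^J(g_j-E_{j-1}g_j)=g_J-g_0+\sum_{j=1}^JE_{j-1}w_j .$$
Then $\|g\|_1\le3$. By orthogonality,
$$\|g\|_2^2\le\sum_{j=1}^J\|g_j-g_{j-1}\|_2^2=\sum_{j=1}^J\Big(\|g_j\|_2^2-\|g_{j-1}\|_2^2+2\tau(g_{j-1}w_j)\Big)\le3\mu .$$
Hölder's inequality now gives
$$\|g\|_{1+\eta}^{1+\eta}\le3\mu^\eta.\tag{9}$$

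The map $I_{\phi_j^\ell}z=\sum_{Q,Q'}\phi^\ell_j(Q,Q')e_Qze_{Q'}$ is an $\mathcal M_{j-1}$-bimodule map. Since $q\le q_{j-1}\in\mathcal M_{j-1}$ and $\Delta_jg=\Delta_jg_j$,
$$q\,I_{\phi_j^\ell}(v)\,q=q\,I_{\phi_j^\ell}(q_{j-1}v_jq_{j-1})\,q=q\,I_{\phi_j^\ell}(g+w_j)\,q .$$
Thus $z_\ell=I_{\phi^\ell}(v-g)-\sum_{j\ge1}I_{\phi_j^\ell}w_j$ satisfies $qz_\ell q=0$. Writing $z_\ell=(1-q)z_\ell+qz_\ell(1-q)$, we get $\tau\{|a_\ell z_\ell|>0\}\le2\tau(1-q)\le2/\mu$. Moreover,
$$I_\phi v=I_\phi g+\sum_{j\ge1}I_{\phi_j}w_j+\sum_{\ell=1}^Na_\ell z_\ell .$$

**Step 3: choice of height.** Estimate the first term by Step 1 with $p=1+\eta$ and by (9). Estimate the second in $L_1$ by (1) and (8), and the third by the trace of its support. By (2),
$$\tau\{|I_\phi v|>2t\}\le C_\eta\frac{\mu^\eta}{t^{1+\eta}}+\frac1t+\frac{2N}\mu .$$
Take $\mu=Nt$. ∎

## 4. Symbols on the motion group

**Theorem 6.** *Let $\sigma>n/2$, $\beta>n-\frac32$ and $\Phi(R,x,y)=m(R^{-1}(y-x))$. Then $W(\Phi)\le C_{n,\sigma,\beta}(\|m\|_\sigma+[m]_\beta)$.*

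We let $\Pi_r$ act on functions on $\mathbb R^n$, sphere by sphere. It is a finite sum of isotypic projections for the action of $O(n)$. So it preserves continuity and is an orthogonal projection on every $H^\sigma$.

**Lemma 7.** *If $h\in H^\sigma$ is supported in $\{|\xi|\le2\}$ and $0\le\sigma'<\sigma$, then*
$$\|\Pi_rh\|_{H^{\sigma'}}\le C2^{-r(\sigma-\sigma')}\|h\|_{H^\sigma}.$$

*Proof.* Put $L_{ij}=\xi_i\partial_j-\xi_j\partial_i$. The operator $\Lambda=1-\sum_{i<j}L_{ij}^2$ acts on $\mathcal H_k$ as the scalar $1+k(k+n-2)\ge(k+1)^2/2$. Fix $\zeta\in C_c^\infty$ equal to $1$ on $\{|\xi|\le2\}$. For each integer $l\ge0$,
$$\|\Pi_r(\zeta f)\|_2\le C2^{-2lr}\|\Lambda^l(\zeta f)\|_2\le C2^{-2lr}\|f\|_{H^{2l}}.$$
Interpolation gives the case $\sigma'=0$. The general case follows from $\|f\|_{H^{\sigma'}}\le\|f\|_2^{1-\sigma'/\sigma}\|f\|_{H^\sigma}^{\sigma'/\sigma}$. ∎

*Proof of Theorem 6.* Normalize so that $\|m\|_\sigma+[m]_\beta\le1$. By Sobolev embedding, $m$ is bounded.

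**Reductions.** For $\nu\in\{0,\frac13\}^n$ and $k\in\mathbb Z$, consider the shifted dyadic partitions
$$\mathcal D_k^\nu=\big\{2^k\big([0,1)^n+z+(-1)^k\nu\big):z\in\mathbb Z^n\big\}.$$
Since $3\nu\in\mathbb Z^n$, $\mathcal D^\nu_k$ refines $\mathcal D^\nu_{k+1}$. The symbol $1_{x=y}$ is the pointwise limit, as $k\to-\infty$, of the symbols of the associated conditional expectations. So $W(1_{x=y})\le1$.

Put $h_{j,r}=\Pi_r(\psi\,m(2^j\cdot))$. Fix $\sigma'\in(n/2,\sigma)$, and fix $\varepsilon$ as in Lemma 4. By Lemma 7, $\|h_{j,r}\|_{H^{\sigma'}}\le C2^{-r(\sigma-\sigma')}$, so $\sum_rh_{j,r}=\psi\,m(2^j\cdot)$ uniformly. By (3) and (4), it suffices to bound $W(\Phi^J)$ independently of $J$, where
$$\Phi^J(R,x,y)=\sum_{|j|\le J}\sum_{r\ge0}h_{j,r}\big(2^{-j}R^{-1}(y-x)\big).$$

Choose a smooth $1$-periodic $\theta_0:\mathbb R\to[0,1]$ that equals $0$ within distance $\frac18$ of $\mathbb Z$ and equals $1$ at distance at least $\frac15$ from $\mathbb Z$. Put $\theta_{1/3}=1-\theta_0$ and $\theta_\nu(x)=\prod_i\theta_{\nu_i}(x_i)$. Then $\sum_\nu\theta_\nu=1$. Since $\frac13-\frac15>\frac18$, the following holds:

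> If $\theta_\nu(2^{-j-4}x)\ne0$ and $|x-y|<2^{j+1}$, then $x$ and $y$ lie in the same cube of $\mathcal D^\nu_{j+4}$.

**Decomposition into tree symbols.** Fix $\nu$ and $r$. Let $c_k(x)$ be the centre of the cube of $\mathcal D_k^\nu$ containing $x$. Define
$$F_j(R,x,y)=\theta_\nu(2^{-j-4}x)\,h_{j,r}\big(2^{-j}R^{-1}(y-x)\big),$$
$$F_{j,s}(R,x,y)=F_j\big(R,c_{j-s}(x),c_{j-s}(y)\big)\quad(s\ge0).$$
Put $F_{j,-1}=0$ and $\delta_{j,s}=F_{j,s}-F_{j,s-1}$. By continuity, $F_j=\sum_{s\ge0}\delta_{j,s}$. The symbol $\delta_{j,s}$ has three properties:

- It depends on $x,y$ only through their cubes in $\mathcal D^\nu_{j-s}$.
- It vanishes when these cubes coincide, because $h_{j,r}(0)=0$.
- It vanishes unless $x,y$ share a cube of $\mathcal D^\nu_{j+4}$.

Therefore, for each residue $i$ modulo $s+4$,
$$\phi_{\nu,r,s,i}=\sum_{|j|\le J,\ j\equiv i}\delta_{j,s}$$
is a tree symbol for the partitions $\mathcal D_k^\nu$ with $k\equiv i+4$. The sum of all these symbols is $\Phi^J$.

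**Estimates.** For $s\ge1$, the maps $u=2^{-j}c_{j-s}$ and $u'=2^{-j}c_{j-s+1}$ differ by at most $\sqrt n\,2^{-s}$. Since $\theta_\nu$ is Lipschitz, Lemma 4 gives, for all $s\ge0$,
$$\|\delta_{j,s}\|_{\mathfrak A}\le C2^{-\varepsilon s}2^{-r(\sigma-\sigma')}.\tag{10}$$
In particular, the series for $\Phi^J$ converges uniformly.

Let $V_r$ be the span of the matrix coefficients of the representations $\mathcal H_k$ with $2^r\le k+1<2^{r+1}$. It is translation invariant and contains every $\delta_{j,s}(\cdot,x,y)$. Its dimension is
$$N_r=\sum_kd_k^2\le C2^{r(2n-3)}.$$
When $R$ is Haar distributed, $R^{-1}\xi$ is uniform on the sphere of radius $|\xi|$. So $\|h_{j,r}(R^{-1}\xi)\|_{L_2(dR)}\le2^{-r\beta}$. Combining this with (10), for any $0<\vartheta<1$,
$$\|\delta_{j,s}(\cdot,x,y)\|_{L_2(O(n))}\le C\min(2^{-r\beta},2^{-\varepsilon s})\le C2^{-r\beta(1-\vartheta)}2^{-\varepsilon\vartheta s}.$$

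Choose $\vartheta$ with $\beta(1-\vartheta)>n-\frac32$. Then, for some $\varepsilon_1>0$, both quantities in (5) for $\phi_{\nu,r,s,i}$ are at most $C2^{-3\varepsilon_1(r+s)}$. Choose $\eta$ so small that $N_r^\eta\le C2^{\varepsilon_1r}$. Proposition 5 gives $W(\phi_{\nu,r,s,i})\le C2^{-2\varepsilon_1(r+s)}$. By (4),
$$W(\Phi^J)^{1/2}\le C\,2^n\sum_{r,s\ge0}(s+4)\,2^{-\varepsilon_1(r+s)},$$
which is finite and independent of $J$. ∎

## 5. Transference to the group

*Proof of Theorem 1.* The group $G$ acts on the right on $\Omega$ by
$$(x,R)g=(x+Rb(g),\,R\alpha_g),$$
and this action preserves $dx\,dR$. Let $\mathcal M=L_\infty(\Omega)\rtimes G$. It is generated by $L_\infty(\Omega)$ and a copy of $\mathcal LG$, with $\lambda_ga\lambda_g^*=a(\cdot\,g)$. Let $e$ be the spectral measure given by indicator functions.

Since $G$ is unimodular and the measure is invariant, the dual weight $\tau$ on $\mathcal M$ is a trace. The map $F\mapsto\int F(\cdot,g)\lambda_g\,dg$ identifies $L_2(\Omega\times G)$ with $L_2(\mathcal M)$; see [Ta, §X.1].

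In this picture, left and right multiplication by $a\in L_\infty(\Omega)$ multiply $F(\omega,g)$ by $a(\omega)$ and by $a(\omega g)$ respectively. Hence $I_\Phi$ multiplies $F((x,R),g)$ by
$$\Phi(R,x,x+Rb(g))=m(b(g)).$$

Let $B_\rho\subset\mathbb R^n$ be the ball of radius $\rho$ about $0$, and put $e_\rho=e(B_\rho\times O(n))$. For bounded $z\in L_2(\mathcal LG)$ we have $\|e_\rho z\|_2^2=\|ze_\rho\|_2^2=|B_\rho|\,\|z\|_2^2$. So $\Theta_\rho z=e_\rho ze_\rho$ extends to $L_2(\mathcal LG)$, and
$$I_\Phi\Theta_\rho=\Theta_\rho T_m,\qquad\|\Theta_\rho z\|_2^2\le|B_\rho|\,\|z\|_2^2,\qquad\|\Theta_\rho v\|_1\le|B_\rho|\,\|v\|_1 .\tag{11}$$
For bounded $v$, the last bound follows by factoring $v$ into two $L_2$ elements. For $v\in L_1\cap L_2$ it follows by truncation.

We claim that for $w\in L_2(\mathcal LG)$ and $t>0$,
$$\tau_G\{|w|>t\}\le\liminf_{\rho\to\infty}|B_\rho|^{-1}\,\tau\{|\Theta_\rho w|>t\}.\tag{12}$$
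This is a Følner argument, as in [NR].

First let $w=\lambda(f)$ with $f\in C_c(G)$. Put $w_\rho=\Theta_\rho w$ and $L=\max_{\operatorname{supp}f}|b|$. For every radius $\rho'$ we have $we_{\rho'}=e_{\rho'+L}we_{\rho'}$, and the same holds for $w^*$. So for a polynomial $P$, with $c=2\deg P+1$ and $\rho>cL$,
$$w_\rho P(w_\rho^*w_\rho)\,e_{\rho-cL}=wP(w^*w)\,e_{\rho-cL}.$$
Since $|B_{\rho-cL}|/|B_\rho|\to1$, it follows that
$$\|wP(w^*w)\|_2^2\le\liminf_{\rho\to\infty}|B_\rho|^{-1}\|w_\rho P(w_\rho^*w_\rho)\|_2^2 .$$
By (11) and uniform approximation on $[0,\|w\|^2]$, this holds for every continuous $P$. Choosing continuous functions $P_k$ with $uP_k(u)^2\uparrow1_{u>t^2}$ proves (12) for such $w$.

For general $w$, approximate in $L_2$ by $w'\in\lambda(C_c(G))$. By (2), (11) and Chebyshev's inequality, $\tau_G\{|w|>t+2\delta\}$ exceeds the right side of (12) by at most $2\delta^{-2}\|w-w'\|_2^2$. Let $w'\to w$ and then $\delta\to0$. This proves the claim.

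Finally, apply (12) to $w=T_mv$. By (11),
$$t\,\tau_G\{|T_mv|>t\}\le\liminf_{\rho\to\infty}|B_\rho|^{-1}\|I_\Phi\Theta_\rho v\|_{1,\infty}\le W(\Phi)\|v\|_1 .$$
Theorem 6 completes the proof. ∎

*Proof of Corollary 2.* (a) Note that $\sigma>n-1\ge n/2$. Choose $\sigma'>\frac12$ with $\sigma-\sigma'>n-\frac32$. The Sobolev trace theorem gives $\|h(\rho\,\cdot)\|_{L_2(\mathbb S)}\le C\|h\|_{H^{\sigma'}}$ for $\frac12\le\rho\le2$. Each sphere about $0$ meets the supports of at most two of the functions $\psi(2^{-j}\cdot)$. So Lemma 7 gives $[m]_{\sigma-\sigma'}\le C\|m\|_\sigma$.

(b) The integer $k=\max(2,n-1)$ exceeds both $n/2$ and $n-\frac32$. The Mikhlin condition gives $\|m\|_k<\infty$. It also gives $[m]_k<\infty$, because $\|\Lambda^{k/2}f\|_{L_2(\mathbb S)}\le C\|f\|_{C^k(\mathbb S)}$.

(c) Here $\Pi_rm=0$ for $r\ge1$, so $[m]_\beta\le\sup|m|$ for every $\beta$.

In each case Theorem 1 applies. The $L_p$ bounds follow by real interpolation with $L_2$ and by duality. ∎

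## 6. Sharpness: proof of Theorem 3

A Hörmander–Mikhlin condition allows an unrelated function on each dyadic annulus. We use one annulus for each column of a matrix with large Schur multiplier norm.

**A spherical polynomial.** Fix real orthonormal bases $(Y_{ka})_{a\le d_k}$ of the spaces $\mathcal H_k$. For an integer $K\ge2$ and signs $\epsilon_{ka}$, put
$$D=\sum_{K\le k<2K}d_k\asymp K^{n-1},\qquad Y=Y_K=D^{-1/2}\sum_{K\le k<2K}\sum_a\epsilon_{ka}Y_{ka}.$$
Then $\|Y\|_2=1$. We can choose the signs so that also
$$\|Y\|_\infty\le C\sqrt{\log K}.$$
Indeed, $\sum_aY_{ka}(\theta)^2=d_k$, so for random signs Hoeffding's inequality gives $\mathbb P(|Y(\theta)|>u)\le2e^{-u^2/2}$. By Bernstein's inequality on great circles, $\|Y\|_\infty$ is at most twice the maximum of $|Y|$ over a $\frac1{4K}$-net. There is such a net with $O(K^{n-1})$ points, and a union bound applies.

**A matrix.** Write $Y_{ka}(R\theta)=\sum_c\pi^k_{ac}(R)Y_{kc}(\theta)$. By Schur orthogonality, the functions $\sqrt{d_k}\,\pi^k_{ac}$ are orthonormal on $O(n)$. Hence so are the functions $Z_{ka}=\sum_{a'}\epsilon_{ka'}\pi^k_{a'a}$. For $R,U\in O(n)$ and $\theta\in\mathbb S$,
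$$Y(UR\theta)=\sum_{k,a,c}(Dd_k)^{-1/2}\,\Big[\sqrt{d_k}\,\pi^k_{ac}(R)\Big]\,\Big[Z_{ka}(U)Y_{kc}(\theta)\Big].\tag{13}$$
The first brackets form a finite orthonormal system in $R$, and the second brackets form one in $(U,\theta)$.

The mean of a continuous map from a compact space to $\mathbb R^d$ is a finite convex combination of its values. Apply this to the Gram matrices of the two systems. We obtain finitely many points $R_i$ and $(U_j,\theta_j)$, with probability weights $\mu_i$ and $\nu_j$, for which both systems remain orthonormal. Put
$$A_{ij}=\sqrt{\mu_i\nu_j},\qquad B_{ij}=Y(U_jR_i\theta_j)\,A_{ij}.$$
The matrix $A$ has rank one and Schatten norm $\|A\|_{S_p}=1$. By (13), the nonzero singular values of $B$ are the numbers $(Dd_k)^{-1/2}\asymp K^{-(2n-3)/2}$, each with multiplicity $d_k^2$. Since $\sum_kd_k^2\asymp K^{2n-3}$,
$$\|B\|_{S_p}\asymp K^{(2n-3)(1/p-1/2)}.\tag{14}$$

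**The symbol.** Carry out this construction for every $K\ge2$, and give each pair $(K,j)$ its own radius $\rho_{K,j}\in\{16^l:l\ge1\}$. Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi(0)=1$, and set
$$m(\xi)=\sum_{K,j}K^{-\kappa}\,\chi\Big(\ell_K\Big(\frac{|\xi|}{\rho_{K,j}}-1\Big)\Big)\,Y_K\Big(U_{K,j}\frac\xi{|\xi|}\Big).$$
The parameters are as follows.

- In case (i) we may assume $n/2<\sigma<n-1$. Take $\ell_K=K$ and $\kappa=\sigma-\frac12$.
- In case (ii), take $\ell_K=1$ and $\kappa=n-\frac74$.

In both cases $0<\kappa<n-\frac32$. Each annulus $\{2^{l-1}<|\xi|<2^{l+1}\}$ meets the support of at most one term, so $m$ is smooth and bounded.

We check its regularity. The rotation fields $L_{ab}=\xi_a\partial_b-\xi_b\partial_a$ preserve the spherical polynomials of degree less than $2K$. By Bernstein's inequality they have norm at most $2K$ on that space, both in $L_2$ and in $L_\infty$. With $\partial_\rho$ the radial derivative,
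$$\partial_b=\frac{\xi_b}{|\xi|}\,\partial_\rho+\sum_a\frac{\xi_a}{|\xi|^2}\,L_{ab}.$$
So for $1\le\ell\le K$, the function $f(\xi)=\chi(\ell(|\xi|-1))\,Y(U\xi/|\xi|)$ satisfies
$$\|\partial^\gamma f\|_2\le C_\gamma K^{|\gamma|}\ell^{-1/2},\qquad\|\partial^\gamma f\|_\infty\le C_\gamma K^{|\gamma|}\sqrt{\log K}.$$
In case (i), interpolation between integer orders gives $\|f\|_{H^\sigma}\le CK^{\sigma-1/2}$, hence $\|m\|_\sigma<\infty$. In case (ii), $K^{n-2-\kappa}\sqrt{\log K}$ is bounded, so $m$ satisfies the Mikhlin condition of order $n-2$.

**The group.** Let $\Gamma\subset\mathbb R^n\rtimes O(n)$ be the countable group, with the discrete topology, generated by all the elements
$$g_{K,i}=(0,R_{K,i}),\qquad h_{K,j}=(\rho_{K,j}\theta_{K,j},I).$$
It has the cocycle $b(\xi,R)=\xi$, $\alpha_{(\xi,R)}=R$. Let $G=\Gamma\times\mathfrak S$, where $\mathfrak S$ is the group of finitary permutations of $\mathbb N$, and let the cocycle ignore the second factor. The $\mathrm{II}_1$ factor $\mathcal L\mathfrak S$ contains matrix units $(e_{ij})$ of every finite size.

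Fix $K$, drop it from the subscripts, and put
$$v=\sum_{i,j}A_{ij}\,\lambda(g_ih_j)\otimes e_{ij}\in\mathcal LG .$$
We have $b(g_ih_j)=\rho_jR_i\theta_j$, so $m(b(g_ih_j))=K^{-\kappa}Y(U_jR_i\theta_j)$. Therefore
$$T_mv=K^{-\kappa}\sum_{i,j}B_{ij}\,\lambda(g_ih_j)\otimes e_{ij}.$$
Pad $A$ and $B$ with zeros to make them square. Then $v$ and $K^{\kappa}T_mv$ are obtained from $1\otimes A$ and $1\otimes B$ by multiplying on the left and right by diagonal unitaries, with entries $\lambda(g_i)$ and $\lambda(h_j)$. By (14),
$$\frac{\|T_mv\|_p}{\|v\|_p}=K^{-\kappa}\frac{\|B\|_{S_p}}{\|A\|_{S_p}}\asymp K^{(2n-3)(1/p-1/2)-\kappa}.$$
Since $\kappa<n-\frac32$, the exponent is positive for all $p$ close to $1$. Letting $K\to\infty$ shows that $T_m$ is unbounded on $L_p(\mathcal LG)$. ∎

For example, when $n=3$ and $1<p<6/5$, there is $\sigma>3/2$ for which $\|m\|_\sigma<\infty$ does not imply $L_p$-boundedness.

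We do not decide the borderline case $\sigma=n-1$ for $n\ge3$, nor the exact range of $p$ when $n/2<\sigma<n-1$.
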